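\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[a4paper,total={6in,8in}]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gr}{\mathrm{Gr}_{+}}
\newcommand{\Eng}{\mathfrak E}
\newcommand{\sX}{\mathsf X}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Stationary Measures and the Lyapunov Spectrum\\ for the Periodic Stochastic Heat Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

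\begin{document}
\maketitle

\begin{abstract}
We compute all Lyapunov exponents of the stochastic heat equation with multiplicative space-time white noise on a circle. For circumference $L$ and noise strength $\beta$, the $k$th exponent equals $-\beta^4/24-(2k-1)\beta^2/(2L)-2\pi^2\lfloor k/2\rfloor^2/L^2$. The proof uses an intertwining operator to construct a stationary $k$-dimensional space of solutions of the periodic O'Connell--Yor polymer. As applications, we prove the replica prediction of Kardar and Emig--Kardar for the free energy of non-crossing polymers at every density, and we find the exact synchronization rate of the periodic KPZ equation.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

The stochastic heat equation
\begin{equation}\label{eq:she}
 \partial_tZ=\tfrac12\partial_x^2Z+\beta\xi Z,\qquad x\in\R/L\Z,
\end{equation}
with space-time white noise $\xi$, describes a directed polymer on a cylinder. The logarithm of a positive solution solves the Kardar--Parisi--Zhang (KPZ) equation. The solution operator is a product of independent random compact operators, so it has Lyapunov exponents $\lambda_1\ge\lambda_2\ge\cdots$. The first exponent is accessible because the Brownian bridge is stationary for the KPZ equation \cite{FQ}. Its value $-\beta^4/24-\beta^2/(2L)$ was found by Brunet and Derrida \cite{BD} and proved by Gu and Komorowski \cite{GK1}. The difference $\lambda_1-\lambda_2$ is the rate at which solutions driven by the same noise merge. Exponential merging is known \cite{Si,Ro,GK2}, but the contraction arguments behind it do not identify the rate.

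Sums of exponents are free energies of non-crossing polymers, a standard model for domain walls and flux lines in a disordered plane. The replica Bethe ansatz of Kardar \cite{Ka} and Emig and Kardar \cite{EmK} predicts that this free energy is a cubic polynomial in the density of lines. On the real line, non-crossing partition functions and their stationary versions were studied in \cite{OW,BLD,GRSS}. On the circle, Corwin, Gu and Sorensen \cite{CGS} found the joint stationary law of positive solutions with prescribed slopes. Positive solutions with equal slopes merge, so the lower exponents require a different object: a stationary $k$-dimensional space of solutions, most of which change sign.

Bufetov and Tian \cite{BT}, building on Aggarwal, Nicoletti and Petrov \cite{ANP}, construct stationary measures of the multispecies half-line ASEP from an \emph{engine}. This is a random operator that can be moved through the dynamics by a local exchange relation, and that turns a trivial stationary state into a nontrivial one. We borrow their term for an operator that also satisfies an exchange relation. Our engine is a random difference operator of order $k$, and its kernel is the stationary space.

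Theorem~\ref{thm:stationary} gives this construction for the periodic O'Connell--Yor polymer, and Theorem~\ref{thm:wronskian} computes the resulting growth rate. Our main result, Theorem~\ref{thm:main}, is the whole Lyapunov spectrum of \eqref{eq:she}. We know of no earlier determination of any $\lambda_k$ with $k\ge2$, and of no earlier proof of the replica prediction.

Several ingredients come from other subjects. The correspondence between planes and periodic difference operators is discussed in \cite{MOST}, and our exchange relation is an infinitesimal relative of the geometric $R$-matrices of \cite{LP,Fr}. The energy $W$ below is the Marsh--Rietsch superpotential of the Grassmannian \cite{MR}. Its integral is of Hori--Vafa type \cite{BCK}, and closely related integrals appear in \cite{COSZ}. We prove the properties of these objects that we need. Intervals with Robin boundary conditions are not treated here.

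\subsection{Stationary planes for the periodic polymer}

Fix integers $1\le k<N$ and a real $a>0$. Throughout the paper,
\[
 \sigma=(-1)^{k-1},\qquad m_j=j-\frac{k+1}2,\quad 1\le j\le k.
\]
Let $B_x$, $x\in\Z/N\Z$, be independent standard Brownian motions. The periodic O'Connell--Yor polymer \cite{OY} is the Stratonovich equation
\begin{equation}\label{eq:oy}
 dv_x=a\,v_{x+1}\,dt+v_x\circ dB_x,\qquad v_{x+N}=\sigma v_x .
\end{equation}
Its solution operator is an $N\times N$ matrix $\Phi_t$. Put
\[
 \gamma_{k,N}(u)=\lim_{t\to\infty}\frac1t\,\E\log\|{\wedge^k}\Phi_t\|,\qquad a=e^{u/N}.
\]

Choosing a basis of a $k$-dimensional space $V$ of such sequences gives vectors $v_x\in\R^k$. For $x_1<\dots<x_k<x_1+N$, write $[x_1,\dots,x_k]=\det(v_{x_1},\dots,v_{x_k})$. By the choice of $\sigma$, this number depends only on the set $I$ of residues of the $x_i$ modulo $N$, and we also call it $p_I$. The \emph{positive Grassmannian} $\Gr$ consists of the planes having a basis with all $p_I>0$. Set
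\begin{equation}\label{eq:W}
 P_x=[x-k+1,\dots,x],\qquad
 w_x=\frac{[x-k+1,\dots,x-1,x+1]}{P_x},\qquad
 W=\sum_{x=0}^{N-1}w_x .
\end{equation}
In the chart where $(v_0,\dots,v_{k-1})$ is the identity matrix, let
\[
 \omega=\frac{dv_k\cdots dv_{N-1}}{P_0P_1\cdots P_{N-1}} .
\]

\begin{definition}
An \emph{engine} is a difference operator with $N$-periodic coefficients,
\[
 (\Eng f)_x=f_{x+1}-\sum_{j=0}^{k-1}c_{j,x}f_{x-j},
\]
whose \emph{output} $V=\Eng^{-1}(0)$ belongs to $\Gr$. By Cramer's rule, each $V\in\Gr$ is the output of exactly one engine, and $c_{0,x}=w_x$. We sample an engine with weight $\prod_xe^{-ac_{0,x}}$ relative to $\omega$, so that its output has law
\[
 \mu_a=\frac{e^{-aW}\omega}{\mathcal Z(a)},\qquad \mathcal Z(a)=\int_{\Gr}e^{-aW}\omega .
\]
\end{definition}

\begin{theorem}\label{thm:stationary}
The constant $\mathcal Z(a)$ is finite, and $\mu_a$ is stationary for the Markov process $V\mapsto\Phi_tV$ on $\Gr$.
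\end{theorem}

For $|\Im u|<N\pi/2$, define
\[
 K(u)=\frac1{2\pi\ii}\int_{1+\ii\R}\Gamma(s)^Ne^{-su}\,ds .
\]

\begin{theorem}\label{thm:wronskian}
Let $N\ge2k$. The Wronskian $\tau(u)=\det\bigl[(-\partial_u)^{i-1}K(u+2\pi\ii m_j)\bigr]_{i,j=1}^k$ has no real zeros, and
\[
 \gamma_{k,N}(u)=-\tau'(u)/\tau(u),\qquad u\in\R .
\]
\end{theorem}

\subsection{The Lyapunov spectrum}

Extend $\xi$ periodically in space. For $z\in\mathbb C\setminus\{0\}$, we solve the It\^o equation \eqref{eq:she} with the twisted condition $Z(t,x+L)=zZ(t,x)$. Let $g_t$ be the heat kernel on $\R$, and put $g_t^z(x,y)=\sum_mz^mg_t(y+mL-x)$. The solution operator on $L^2([0,L))$ has kernel
\begin{equation}\label{eq:chaos}
 G^z_{s,t}(x,y)=\sum_{n\ge0}\beta^n\int g^z_{t-t_n}(x,x_n)\cdots g^z_{t_1-s}(x_1,y)\prod_{i=1}^n\xi(dt_i,dx_i),
\end{equation}
where $s<t_1<\dots<t_n<t$ and $x_i\in[0,L)$. By Kingman's theorem, almost surely,
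\[
 \Lambda_k(z):=\lim_{n\to\infty}\frac1n\log\|{\wedge^k}G^z_{0,n}\|
 =\inf_n\frac1n\,\E\log\|{\wedge^k}G^z_{0,n}\| .
\]
The Lyapunov exponents are defined by $\Lambda_k(z)=\lambda_1(z)+\dots+\lambda_k(z)$. For $\beta=0$ they are the numbers $\Re(\zeta^2)/(2L^2)$ with $e^\zeta=z$, listed in nonincreasing order. We denote these by $\lambda_k^0(z)$.

\begin{theorem}\label{thm:main}
For all $L,\beta>0$, $z\ne0$ and $k\ge1$,
\[
 \lambda_k(z)=\lambda_k^0(z)-\frac{(2k-1)\beta^2}{2L}-\frac{\beta^4}{24}.
\]
In particular, the spectrum of the periodic equation \eqref{eq:she} is simple and is given by
\[
 \lambda_k=-\frac{\beta^4}{24}-\frac{(2k-1)\beta^2}{2L}-\frac{2\pi^2}{L^2}\Bigl\lfloor\frac k2\Bigr\rfloor^2 .
\]
\end{theorem}

The twist is needed even for the periodic statement. Positivity gives access to $\Lambda_k(z)$ only when $\sigma z>0$, so for even $k$ we reach $z=1$ by continuation through complex twists.

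\subsection{Non-crossing polymers and synchronization}

Let $\mathcal C=\{0<x_1<\dots<x_k<L\}$. The operator ${\wedge^k}G^z_{s,t}$ acts on $L^2(\mathcal C)$ with kernel
\[
 D_{s,t}(\mathbf x,\mathbf y)=\det\bigl[G^z_{s,t}(x_i,y_j)\bigr]_{i,j=1}^k .
\]
For $z=\sigma$, this is the partition function of $k$ non-crossing polymers on the cylinder.

\begin{corollary}\label{cor:kardar}
Let $z=\sigma$ and $\rho=k/L$. As $n\to\infty$, in $L^1$,
\[
 \frac1{nL}\log\int_{\mathcal C\times\mathcal C}D_{0,n}\ \longrightarrow\
 -\frac{\beta^4}{24}\rho-\frac{\beta^2}2\rho^2-\frac{\pi^2}6\rho^3+\frac{\pi^2\rho}{6L^2}.
\]
\end{corollary}

The first three terms are the prediction of \cite{Ka,EmK} in the It\^o normalization. The last term is the entire finite-size correction.

\begin{corollary}\label{cor:sync}
Let $\delta_n$ be the supremum of $\max(h_n-\tilde h_n)-\min(h_n-\tilde h_n)$ over all pairs $h=\log Z$, $\tilde h=\log\tilde Z$, where $Z,\tilde Z$ solve \eqref{eq:she} with the same noise and positive continuous initial data. Almost surely,
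\[
 \lim_{n\to\infty}\frac1n\log\delta_n=-\frac{\beta^2}L-\frac{2\pi^2}{L^2}.
\]
\end{corollary}

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} collects general tools. Section~\ref{sec:engine} contains the exchange relation and the proof of Theorem~\ref{thm:stationary}. In Section~\ref{sec:exponents} we prove Theorem~\ref{thm:wronskian} and find its large $N$ asymptotics. Theorem~\ref{thm:main} is proved in Section~\ref{sec:limit}, and the corollaries in Section~\ref{sec:application}.

\paragraph{AI use.}
This paper was produced by an AI system. None of its arguments relies on a computer calculation.

\section{Preliminaries}\label{sec:prelim}

The tools in this section are standard, or are short consequences of standard results.

\subsection{Non-colliding paths}\label{subsec:paths}

Let $(Sf)_x=f_{x+1}$. Applying \eqref{eq:oy} to each column of a determinant gives
\begin{equation}\label{eq:plucker}
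 dp_I=a(\sX p)_I\,dt+p_I\circ\sum_{x\in I}dB_x,\qquad
 (\sX p)_I=\sum_{x\in I,\ x+1\notin I}p_{(I\setminus\{x\})\cup\{x+1\}} .
\end{equation}
The matrix $\sX$ is nonnegative and irreducible. It is the action of the orthogonal matrix $S$ on $\wedge^k\R^N$ as a derivation. Hence it is normal, and its eigenvalues are the sums of $k$ distinct $N$th roots of $\sigma$. Its Perron--Frobenius eigenvalue is
\begin{equation}\label{eq:kappa}
 \kappa=\sum_{j=1}^k\cos(2\pi m_j/N),
\end{equation}
and all other eigenvalues have smaller real part.

If the twist $\sigma$ is replaced by $\sigma e^\theta$, then \eqref{eq:plucker} holds for $I\subset\{0,\dots,N-1\}$ with a factor $e^\theta$ on the move $N-1\to0$. Solving it by iteration gives the following \emph{path representation}. Each entry of ${\wedge^k}\Phi_t$ is an integral, against a positive measure on trajectories of $k$ non-colliding walkers, of an integer power of $e^\theta$ times the exponential of a sum of increments of $B$. In particular, $\Phi_t$ preserves $\Gr$ when $\theta=0$.

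We also use the Brownian counterpart: for real $\theta$ and $z=\sigma e^\theta$,
\begin{equation}\label{eq:km}
 \det[g_t^z(x_i,y_j)]>0,\qquad \mathbf x,\mathbf y\in\mathcal C .
\end{equation}
Indeed, by the reflection principle \cite{HW}, this determinant is a positive combination of transition densities of Brownian motion killed on leaving the connected domain $\{x_1<\dots<x_k<x_1+L\}$.

\subsection{Periodic totally nonnegative matrices}

A matrix is \emph{totally nonnegative} if all its minors are nonnegative.

\begin{theorem}[Gantmacher--Krein \cite{GaK}; see also {\cite[Section~3]{KW}}]\label{thm:gk}
Let $f\ne0$ be a real vector in the kernel of a finite totally nonnegative matrix with $n$ linearly independent rows. Then signs can be assigned to the zero entries of $f$ so that $f$ has at least $n$ sign changes.
\end{theorem}

Statements close to the next lemma are known for totally nonnegative loop groups \cite{LP}.

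\begin{lemma}\label{lem:zeros}
Let $\mathbf M=(M_{ij})_{i,j\in\Z}$ be totally nonnegative, with $M_{i+k,j+k}=M_{ij}$ and $M_{ij}=0$ for $|i-j|>b$. Put $M(z)=\bigl[\sum_mz^mM_{i,j+mk}\bigr]_{i,j=1}^k$. If $\det M\not\equiv0$, then every zero $z\ne0$ of $\det M$ satisfies $(-1)^kz\in(0,\infty)$.
\end{lemma}

\begin{proof}
A finite linear relation between rows of $\mathbf M$ would give a nonzero Laurent polynomial left null vector of $M(z)$. Hence the rows are linearly independent.

Suppose that $M(z)c=0$ with $c_l=1$, and that $(-1)^kz$ has argument $\vartheta\notin2\pi\Z$. The sequence $f_{j+mk}=\Re(e^{\ii\varphi}z^mc_j)$ satisfies $\mathbf Mf=0$. For generic $\varphi$, the numbers
\[
 (-1)^{mk}f_{l+mk}=|z|^m\cos(\varphi+m\vartheta),\qquad m\ge0,
\]
are nonzero and change sign infinitely often. At each change, the block $f_{l+mk},\dots,f_{l+(m+1)k}$ contains two neighbors of equal sign, whatever signs are given to its zeros.

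On the other hand, rows $1,\dots,n$ of $\mathbf M$ are supported on the columns $1-b,\dots,n+b$. By Theorem~\ref{thm:gk}, for some choice of signs, fewer than $2b$ pairs of neighbors in this range have equal sign. This is a contradiction for large $n$.
\end{proof}

\subsection{Convex functions of Gaussian noise}

The following use of Ehrhard's inequality is due to Paouris and Valettas \cite{PV}.

\begin{lemma}\label{lem:tail}
Let $f$ be a continuous convex function of a Gaussian vector in a separable Banach space, and let $0<\delta'<\delta<1$. If $\Prob(f>t_0)\ge\delta$ and $\Prob(f>t_1)\le\delta'$, then
\[
 \E(t_0-f)_+^2\le C(\delta,\delta')\,(t_1-t_0)^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the standard normal distribution function. Ehrhard's inequality \cite{Eh}, applied to the convex sets $\{f\le t\}$, says that $\phi(t)=\mathcal N^{-1}(\Prob(f\le t))$ is concave. Put $c=\mathcal N^{-1}(1-\delta')-\mathcal N^{-1}(1-\delta)>0$. Concavity gives $\phi(t_0-r(t_1-t_0))\le\mathcal N^{-1}(1-\delta)-cr$ for $r\ge0$. Integrating this Gaussian tail bound proves the lemma.
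\end{proof}

\subsection{Products of random compact operators}

\begin{lemma}\label{lem:finite-rank}
Let $A_1,A_2,\dots$ be i.i.d.\ compact operators on a Hilbert space, with $\E\log^+\|A_1\|<\infty$. Suppose that $\Pi_n=A_n\cdots A_1$ has top exponent $\Lambda>-\infty$, and let $e_1,e_2,\dots$ span a dense subspace. Then there are $r\ge1$ and $c>0$ such that, for infinitely many $n$,
\[
 \Prob\Bigl(\max_{i,j\le r}|\langle e_i,\Pi_ne_j\rangle|\ge c\|\Pi_n\|\Bigr)\ge\frac12 .
\]
\end{lemma}

\begin{proof}
Put $a_n=\E\log\|\Pi_n\|$. Since $a_n/n\to\Lambda$, infinitely many $n$ satisfy $a_n-a_{n-1}\ge\Lambda-1$. For these $n$, the nonnegative variable
\[
 U=\log\|A_n\cdots A_2\|+\log\|A_1\|-\log\|\Pi_n\|
\]
has mean at most $a_1-\Lambda+1$. Let $Q_r$ be the orthogonal projection onto the span of $e_1,\dots,e_r$. Then
\[
 \frac{\|\Pi_n(1-Q_r)\|}{\|\Pi_n\|}\le e^U\,\frac{\|A_1(1-Q_r)\|}{\|A_1\|}.
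\]
By compactness, the last fraction tends to zero almost surely as $r\to\infty$. So, for an $r$ independent of $n$, the left side is at most $1/3$ with probability at least $3/4$. The same holds for $(1-Q_r)\Pi_n$. On both events $\|Q_r\Pi_nQ_r\|\ge\|\Pi_n\|/3$, and equivalence of norms in finite dimension finishes the proof.
\end{proof}

\section{The engine and stationarity}\label{sec:engine}

We first move the engine through one infinitesimal step of the dynamics. We then check that $\mu_a$ has finite mass and deduce Theorem~\ref{thm:stationary}.

\subsection{The exchange relation}

Let $E_y$ be multiplication by the indicator of the residue class of $y$ modulo $N$. Let $X$ and $H_y$ be the vector fields on $\Gr$ induced by the linear flows $\dot v=Sv$ and $\dot v=E_yv$. The process $\Phi_tV$ has generator
\[
 \mathcal L=aX+\frac12\sum_{y=0}^{N-1}H_y^2 .
\]
Vector fields act on the engine through its coefficients, which are functions of $V$.

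\begin{proposition}\label{prop:exchange}
Let $r$ be multiplication by $r_x=w_{x+1}-w_x$. Then
\begin{equation}\label{eq:exchange}
 X\Eng+\Eng S=(S+r)\Eng,\qquad H_y\Eng+\Eng E_y=E_{y-1}\Eng .
\end{equation}
Consequently,
\begin{equation}\label{eq:XW}
 XW=-\frac12\sum_x(w_{x+1}-w_x)^2,\qquad H_yW=w_{y-1}-w_y,\qquad \sum_yH_y^2W=2W .
\end{equation}
\end{proposition}

\begin{proof}
Differentiating $\Eng v=0$ along the two flows shows that the left sides in \eqref{eq:exchange} annihilate $V$. So do the right sides. In each identity, the coefficients of $f_{x+2}$ and $f_{x+1}$ in row $x$ agree. The difference of the two sides is therefore a combination of $f_{x-k+1},\dots,f_x$ that vanishes on $V$. It is zero because $P_x\ne0$.

Comparing coefficients of $f_x$, with $c_{1,x}=0$ when $k=1$, gives
\[
 Xw_x=w_x(w_{x+1}-w_x)+c_{1,x+1}-c_{1,x},\qquad
 H_yw_x=(\mathbf 1_{y=x+1}-\mathbf 1_{y=x})\,w_x .
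\]
Summing around the ring yields \eqref{eq:XW}.
\end{proof}

In integrated form, \eqref{eq:exchange} reads $\Eng_t\Phi_t=\widetilde\Phi_t\Eng_0$. Here $\widetilde\Phi$ solves \eqref{eq:oy} with $B_x$ replaced by $B_{x+1}+a\int r_x\,dt$. This identity resembles the commutation relation in \cite{BT}.

\subsection{Integrability}

\begin{lemma}\label{lem:integrable}
There is $d=d(N)$ such that $p_I/p_J\le(1+W)^d$ on $\Gr$ for all $I,J$. Moreover, $\omega(W\le R)$ grows at most polynomially in $R$. Hence every polynomial in the ratios $p_I/p_J$ is integrable against $e^{-aW}\omega$.
\end{lemma}

\begin{proof}
For a $(k-1)$-subset $J\subset\{x+2-N,\dots,x-1\}$, we claim that
\[
 p_{J\cup\{x+1\}}/p_{J\cup\{x\}}\le w_x .
\]
Equality holds for $J=\{x-k+1,\dots,x-1\}$. For any other $J$, choose $y\in J$ with $y+1\notin J$ and $y+1<x$. Omitting the common indices $J\setminus\{y\}$, the three-term Pl\"ucker relation is
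\[
 p_{y,x}\,p_{y+1,x+1}=p_{y,y+1}\,p_{x,x+1}+p_{y,x+1}\,p_{y+1,x}.
\]
So replacing $y$ by $y+1$ increases the ratio, and iteration proves the claim.

Thus each move in \eqref{eq:plucker} multiplies $p_I$ by at most $W$, and irreducibility of $\sX$ gives the first assertion. In the chart defining $\omega$, the coordinates are ratios $\pm p_I/p_J$, and the density is a product of such ratios. This gives the second assertion.
\end{proof}

\subsection{Stationarity}

\begin{proof}[Proof of Theorem~\ref{thm:stationary}]
Finiteness of $\mathcal Z(a)$ follows from Lemma~\ref{lem:integrable}.

Consider the measure $\prod_{x=0}^{N-1}dv_x/P_x$ on $k\times N$ matrices with positive maximal minors. Factoring out $g=(v_0,\dots,v_{k-1})$ expresses it as the product of $\omega$ and the two-sided Haar measure $dg/(\det g)^k$. The flows of $X$ and $H_y$ commute with changes of basis, so their divergences with respect to $\omega$ can be computed on matrices.

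The field $H_y$ scales $k$ coordinates and $k$ of the minors $P_x$, so it is divergence-free. The field $X$ is linear with zero trace, and $XP_x=w_xP_x$, so its divergence is $-W$. By \eqref{eq:XW}, the adjoint of $\mathcal L$ with respect to $\omega$ therefore satisfies
\[
 e^{aW}\mathcal L^*e^{-aW}
 =a^2XW+aW+\frac{a^2}2\sum_y(H_yW)^2-\frac a2\sum_yH_y^2W=0 .
\]
Thus $\int\mathcal Lf\,d\mu_a=0$ for all $f\in C_c^\infty(\Gr)$. By Echeverr\'ia's theorem \cite[Theorem~4.9.17]{EK}, the martingale problem for $\mathcal L$ then has a stationary solution with marginal $\mu_a$. The coefficients are smooth and $\Phi_tV$ never leaves $\Gr$, so the martingale problem is well posed. This solution therefore has the law of $\Phi_tV$ with $V\sim\mu_a$.
\end{proof}

\begin{corollary}\label{cor:furstenberg}
We have $\gamma_{k,N}(u)=-\dfrac d{du}\log\mathcal Z(e^{u/N})$.
\end{corollary}

\begin{proof}
Start from $\mu_a$, independently of $B$. By \eqref{eq:plucker},
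\[
 d\sum_x\log P_x=aW\,dt+k\sum_xdB_x .
\]
The matrix ${\wedge^k}\Phi_t$ is nonnegative and maps $p(0)$ to $p(t)$. By Lemma~\ref{lem:integrable}, $\log\|{\wedge^k}\Phi_t\|$ differs from $\log(P_x(t)/P_x(0))$ by at most $C\log(2+W(0))+C\log(2+W(t))$. The mean of this error is finite and independent of $t$. Hence $N\gamma_{k,N}=a\int W\,d\mu_a=-a\mathcal Z'(a)/\mathcal Z(a)$.
\end{proof}

\section{Exponents of the periodic polymer}\label{sec:exponents}

Stationarity yields a linear differential system in the parameter $a$. It is the quantum differential equation of the Grassmannian, obtained by other means in \cite{MR}. As in \cite{GGI}, we identify the relevant solution by its rate of decay.

\subsection{A differential system}

Represent residues by $0,\dots,N-1$, let $I_0=\{0,\dots,k-1\}$, and put
\[
 F_I(a)=\int_{\Gr}\frac{p_I}{p_{I_0}}\,e^{-aW}\omega,\qquad
 d_I=\sum_{y\in I}y-\binom k2 .
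\]
Note that $F_I>0$ and $F_{I_0}=\mathcal Z$.

\begin{lemma}
For every $I$,
\begin{equation}\label{eq:ode}
 -aF_I'=Na\,(\sX F)_I+d_IF_I .
\end{equation}
\end{lemma}

\begin{proof}
Write $\langle\cdot\rangle$ for integration against $e^{-aW}\omega$. Let $f=p_I/p_{I_0}$ and $n_y=\mathbf 1_{y\in I}-\mathbf 1_{y\in I_0}$, so that $H_yf=n_yf$. All functions below are integrable by Lemma~\ref{lem:integrable}. The flow of $H_y$ preserves $\Gr$ and $\omega$, so $\int H_y(fe^{-aW})\,\omega=0$. That is,
\begin{equation}\label{eq:ward}
 a\langle fw_y\rangle=a\langle fw_{y-1}\rangle-n_yF_I .
\end{equation}
Theorem~\ref{thm:stationary} and It\^o's formula give $\langle\mathcal Lf\rangle=0$. Since $p_{I_0}=P_{k-1}$, this reads
\[
 a\langle fw_{k-1}\rangle=a(\sX F)_I+\frac12\sum_yn_y^2\,F_I .
\]
Now $\frac12\sum_yn_y^2=-\sum_{y=0}^{k-1}n_y$. Comparing with the sum of \eqref{eq:ward} over $0\le y<k$, we get $\langle fw_{-1}\rangle=(\sX F)_I$. Using \eqref{eq:ward} again,
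\[
 -aF_I'=a\sum_{y=0}^{N-1}\langle fw_y\rangle=Na(\sX F)_I-\sum_{y=0}^{N-1}(N-y)n_y\,F_I .
\]
Finally, $\sum_yn_y=0$ and $\sum_yyn_y=d_I$.
\end{proof}

\subsection{The Wronskian formula}

\begin{proof}[Proof of Theorem~\ref{thm:wronskian}]
Pair \eqref{eq:ode} with the positive left eigenvector of $\sX$. Since $F$ is positive, the logarithmic derivative of this pairing is $-N\kappa+O(1/a)$. Hence
\begin{equation}\label{eq:decay}
 \|F(a)\|\le e^{-N\kappa a+o(a)},\qquad a\to\infty .
\end{equation}

We construct a second solution with the same decay. From $\Gamma(s+1)=s\Gamma(s)$ we get $(-\partial_u)^NK=e^uK$. Therefore the functions
\[
 f_y^{(j)}(a)=a^{-y}\bigl((-\partial_u)^yK\bigr)(N\log a+2\pi\ii m_j),\qquad 0\le y\le N,
\]
satisfy $-a\,\partial_af_y=Naf_{y+1}+yf_y$ for $y<N$, and $f_N=\sigma f_0$. It follows that
\[
 \widetilde F_I(a)=a^{\binom k2}\det\bigl[f_y^{(j)}(a)\bigr]_{y\in I,\,1\le j\le k}
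\]
solves \eqref{eq:ode}, and $\widetilde F_{I_0}(a)=\tau(N\log a)$. By Mellin inversion and analytic continuation,
\[
 K(N\log b)=\int_{x_1+\dots+x_N=0}\exp\Bigl(-b\sum_ie^{x_i}\Bigr)\,dx_1\cdots dx_{N-1},\qquad \Re b>0 .
\]
Take $b=ae^{2\pi\ii m_j/N}$, which has positive real part because $N\ge2k$. Since $\sum_ie^{x_i}\ge N$, we obtain $|f_y^{(j)}(a)|\le\exp(-Na\cos(2\pi m_j/N)+o(a))$. By \eqref{eq:kappa}, $\widetilde F$ also satisfies \eqref{eq:decay}.

Thus $\|F\wedge\widetilde F\|\le e^{-2N\kappa a+o(a)}$. Let $\kappa'<\kappa$ be the largest real part among the other eigenvalues of $\sX$. If $F\wedge\widetilde F\ne0$, then \eqref{eq:ode} and normality of $\sX$ give
\[
 \frac d{da}\log\|F\wedge\widetilde F\|\ge-N(\kappa+\kappa')-O(1/a),
\]
which is incompatible with this bound. Hence $\widetilde F=cF$ for a constant $c$, and $\tau(u)=c\,\mathcal Z(e^{u/N})$.

The analytic functions $K(u+2\pi\ii m_j)$ are linearly independent, because their transforms $\Gamma(s)^Ne^{-2\pi\ii m_js}$ are. So $c\ne0$, and Corollary~\ref{cor:furstenberg} completes the proof.
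\end{proof}

\subsection{Large $N$ asymptotics}

Put $\theta_j=\theta+2\pi\ii m_j$ and define the polynomial
\begin{equation}\label{eq:star}
 \Lambda^*(\theta)=-\frac k{24}-\frac{k^2}{2L}+\frac1{2L^2}\sum_{j=1}^k\theta_j^2
 =-\frac k{24}-\frac{k^2}{2L}-\frac{\pi^2k(k^2-1)}{6L^2}+\frac{k\theta^2}{2L^2}.
\end{equation}

\begin{proposition}\label{prop:asymptotics}
Fix $k$, $L$ and $\theta\in\R$, and let $\eps=L/N$. As $N\to\infty$,
\[
 \gamma_{k,N}(\theta-N\log\eps)=\frac k\eps+\frac k2+\frac{k\theta}L+\eps\Lambda^*(\theta)+o(\eps).
\]
\end{proposition}

\begin{proof}
Let $\psi=\Gamma'/\Gamma$, and define $s_0>0$ by $\psi(s_0)=-\log\eps$. The expansion $\psi(s+\frac12)=\log s+\frac1{24s^2}+O(s^{-4})$ and its derivatives give
\begin{equation}\label{eq:saddle}
 s_0=\frac1\eps+\frac12-\frac\eps{24}+O(\eps^3),\quad
 N\psi'(s_0)=L+O(\eps^2),\quad
 N\psi''(s_0)=-L\eps+O(\eps^2).
\end{equation}
Also $N|\psi'''(s_0+\ii t)|\le N\psi'''(s_0)=O(\eps^2)$ for real $t$. Hence
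\[
 \phi_N(t)=\bigl(\eps^{\ii t}\,\Gamma(s_0+\ii t)/\Gamma(s_0)\bigr)^N\longrightarrow e^{-Lt^2/2}.
\]
Moreover,
\[
 |\phi_N(t)|=\prod_{n\ge0}\Bigl(1+\frac{t^2}{(s_0+n)^2}\Bigr)^{-N/2}
 \le\exp\Bigl(-\frac N4\min\Bigl\{\frac{t^2}{s_0},|t|\Bigr\}\Bigr),
\]
which justifies the limits and the integration by parts below.

Let $\Delta$ denote the Vandermonde determinant, and set
\[
 J_N[f]=\int_{\R^k}f(t)\,\Delta(t)\prod_{j=1}^k\phi_N(t_j)e^{-\ii t_j\theta_j}\,dt,
 \qquad \{f\}=\frac{J_N[f]}{J_N[1]} .
\]
Move the contours in $\tau$ to $\Re s=s_0$ and expand the determinant. Theorem~\ref{thm:wronskian} becomes
\begin{equation}\label{eq:gamma-int}
 \gamma_{k,N}(\theta-N\log\eps)=ks_0+\Bigl\{\sum_j\ii t_j\Bigr\}.
\end{equation}
Since $\Delta$ is harmonic, the limit of $J_N[1]$ is
\[
 \int_{\R^k}\Delta(t)\prod_je^{-Lt_j^2/2-\ii t_j\theta_j}\,dt
 =C_k\,L^{-k^2/2}\,\Delta(\theta_1,\dots,\theta_k)\,e^{-\sum_j\theta_j^2/(2L)}\ne0 .
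\]
Taking its logarithmic derivative in $L$, we find
\begin{equation}\label{eq:second-moment}
 -\frac12\Bigl\{\sum_jt_j^2\Bigr\}\longrightarrow-\frac{k^2}{2L}+\frac1{2L^2}\sum_j\theta_j^2 .
\end{equation}
Next integrate by parts with $\sum_j\partial_{t_j}$, which annihilates $\Delta$. This gives
\[
 \Bigl\{N\sum_j\bigl(\psi(s_0+\ii t_j)-\psi(s_0)\bigr)\Bigr\}=\sum_j\theta_j=k\theta .
\]
By Taylor's formula and \eqref{eq:saddle},
\[
 \Bigl\{\sum_j\ii t_j\Bigr\}=\frac{k\theta}L-\frac\eps2\Bigl\{\sum_jt_j^2\Bigr\}+O(\eps^2).
\]
Substituting this, \eqref{eq:saddle} and \eqref{eq:second-moment} into \eqref{eq:gamma-int} proves the claim.
\end{proof}

\section{Passage to the stochastic heat equation}\label{sec:limit}

Lyapunov exponents are in general only upper semicontinuous, so the limits $N\to\infty$ and $t\to\infty$ have to be exchanged with care. Subsection~\ref{subsec:approx} couples the two models. Subsection~\ref{subsec:real} exchanges the limits for positive twists, and Subsection~\ref{subsec:complex} treats all other twists.

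The scaling $(t,x)\mapsto(\beta^4t,\beta^2x)$ reduces the problem to $\beta=1$. It also changes the time step in the definition of $\Lambda_k$. The value of this step plays no role below, so we continue to write it as $1$. Throughout, $z=\sigma e^\theta$.

\subsection{Approximation at fixed time}\label{subsec:approx}

Let $\eps=L/N$ and $j_t(x)=\lfloor x/\eps-t/\eps^2\rfloor$. The level sets of $j_t$ are moving cells of length $\eps$. Let $B_j(t)$ be $\eps^{-1/2}$ times the integral of $\xi$ over the region swept by cell $j$ up to time $t$. These are independent Brownian motions indexed by $\Z/N\Z$. Let $\Phi^\eps_{s,t}$ be the solution matrix on $\Z$ of the It\^o equation
\begin{equation}\label{eq:scaled}
 dv_j=\eps^{-2}(v_{j+1}-v_j)\,dt+\eps^{-1/2}v_j\,dB_j ,
\end{equation}
and put
\[
 G^{\eps,z}_{s,t}(x,y)=\eps^{-1}\sum_mz^m\,\Phi^\eps_{s,t}\bigl(j_t(x),j_s(y+mL)\bigr).
\]
This operator extends a function with twist $z$, averages it over cells, runs \eqref{eq:scaled}, and restricts the resulting step function to $[0,L)$. These operators form a cocycle. We mark quantities built from it with a superscript $\eps$.

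For real $\theta$, substituting $v_j=e^{\theta j/N}\tilde v_j$ and rescaling time by $\eps$ turns \eqref{eq:scaled} into \eqref{eq:oy}, with $a=e^{\theta/N}/\eps$ and an extra drift $-(1/\eps+1/2)\tilde v_j$. The cells meeting $[0,L)$ at time $t$ have $j=-t/\eps^2+O(N)$, so $e^{\theta j/N}$ is comparable to $e^{-\theta t/(\eps L)}$ there. By Proposition~\ref{prop:asymptotics},
\begin{equation}\label{eq:discrete-limit}
 \Lambda_k^\eps(z)=\frac1\eps\Bigl(\gamma_{k,N}(\theta-N\log\eps)-\frac k\eps-\frac k2-\frac{k\theta}L\Bigr)\longrightarrow\Lambda^*(\theta),\qquad\theta\in\R .
\end{equation}

The next lemma is a periodic form of the intermediate disorder limit \cite{AKQ,Ni}.

\begin{lemma}\label{lem:approx}
For fixed $s<t$ and $q<\infty$, we have $G^{\eps,z}_{s,t}(x,y)\to G^z_{s,t}(x,y)$ in $L^q(\Prob)$, with bounded norms. Both statements are uniform in $x,y\in[0,L)$ and locally uniform in $z\ne0$.
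\end{lemma}

\begin{proof}
Iterating \eqref{eq:scaled} gives \eqref{eq:chaos} with $g^z_{t-s}$ replaced by
\[
 g^{\eps,z}_{s,t}(x,y)=\eps^{-1}\sum_mz^m\,\Prob\bigl(\mathrm{Poi}((t-s)/\eps^2)=j_s(y+mL)-j_t(x)\bigr).
\]
On a bounded time interval, the weight $|z|^m$ can be absorbed, up to a bounded factor, by multiplying the Poisson mean by $|z|^{1/N}$. Unimodality of the Poisson law then gives
\[
 |g^{\eps,z}_{s,t}|\le g^{\eps,|z|}_{s,t}\le C(t-s)^{-1/2}.
\]
By the local central limit theorem, $g^{\eps,z}_{s,t}\to g^z_{t-s}$ uniformly for fixed $s<t$.

In the squared modulus of the $n$th chaos kernel, bound one copy of each factor by its supremum and integrate the other copies by the Chapman--Kolmogorov equation. The spatial integral is at most $C^{n+1}\prod_{i=0}^n(t_{i+1}-t_i)^{-1/2}$, where $t_0=s$ and $t_{n+1}=t$. The time integral of this bound is at most $C^{n+1}/\Gamma(\frac{n+1}2)$, after enlarging $C$. Dominated convergence gives $L^2$ convergence of each chaos. On the $n$th chaos the $L^q$ norm is at most $(q-1)^{n/2}$ times the $L^2$ norm for $q\ge2$, so the series can be summed.
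\end{proof}

The operators $G^{\eps,z}_{s,t}$ are holomorphic in $z$. By Cauchy's formula, they converge in probability in Hilbert--Schmidt norm, locally uniformly in $z$. We use the resulting holomorphic version of $G^z_{s,t}$.

For compact sets $A,A'\subset\mathcal C$ of positive measure, put
\[
 Y_n(A,A')=\int_A\int_{A'}D_{0,n}(\mathbf x,\mathbf y)\,d\mathbf y\,d\mathbf x .
\]
Then $|Y_n(A,A')|\le C\|{\wedge^k}G^z_{0,n}\|$. For real $\theta$, the path representation gives $D^\eps\ge0$, and hence $D\ge0$.

\begin{lemma}\label{lem:log}
Let $\theta\in\R$. Then $Y_n(A,A')>0$ almost surely, and $\log Y_n^\eps(A,A')\to\log Y_n(A,A')$ in $L^1$. There is $C_A<\infty$ such that, for $\mathbf x,\mathbf y\in A$ and all small $\eps$,
\[
 \E|\log D^\eps_{0,1}(\mathbf x,\mathbf y)|\le C_A,\qquad
 \E|\log D_{0,1}(\mathbf x,\mathbf y)|\le C_A .
\]
\end{lemma}

\begin{proof}
Let $Y$ be either $Y_n^\eps(A,A')$ or $D_{0,1}^\eps(\mathbf x,\mathbf y)$. By the path representation, $\log Y$ is a continuous convex function of $B$.

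Distinct sites have independent noises, so minors of solutions of \eqref{eq:scaled} acquire no It\^o correction. Thus $\E D^\eps=\det[g^{\eps,z}(x_i,y_j)]$. By \eqref{eq:km} and Lemma~\ref{lem:approx}, $\E Y\ge c$ and $\E Y^2\le C$, uniformly in small $\eps$ and in $\mathbf x,\mathbf y\in A$.

The Paley--Zygmund and Markov inequalities now verify the hypotheses of Lemma~\ref{lem:tail} for $\log Y$, with uniform constants. So $\E(\log Y)^2$ is uniformly bounded. Together with Lemma~\ref{lem:approx}, this proves all the assertions.
\end{proof}

\subsection{Positive twists}\label{subsec:real}

A \emph{box} is a product $R=I_1\times\dots\times I_k\subset\mathcal C$ of nondegenerate closed intervals. Indicators of boxes span a dense subspace of $L^2(\mathcal C)$.

\begin{proposition}\label{prop:real}
For $\theta\in\R$, we have $\Lambda_k(z)=\Lambda^*(\theta)$. Moreover, $n^{-1}\log Y_n(R,R')\to\Lambda^*(\theta)$ in $L^1$ for all boxes $R,R'$.
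\end{proposition}

\begin{proof}
\emph{Lower bound.} For each $n$, we have $\Lambda_k^\eps\le n^{-1}\E\log\|{\wedge^k}G^{\eps,z}_{0,n}\|$. The norms converge in probability, and the positive parts of their logarithms are uniformly integrable. Fatou's lemma and \eqref{eq:discrete-limit} give $\Lambda^*\le n^{-1}\E\log\|{\wedge^k}G^z_{0,n}\|$. Hence $\Lambda^*\le\Lambda_k$, and in particular $\Lambda_k$ is finite.

\emph{Superadditivity.} Fix $A$ and write $Y_n=Y_n(A,A)$. Restricting the positions at times $m$ and $m+1$ to $A$ gives
\[
 Y_{n+m+1}\ge\int_A\int_Af(\mathbf x)\,D_{m,m+1}(\mathbf x,\mathbf y)\,\tilde f(\mathbf y)\,d\mathbf y\,d\mathbf x .
\]
Here $f,\tilde f\ge0$ are independent of $D_{m,m+1}$, and their integrals over $A$ have the laws of $Y_n$ and $Y_m$. Apply Jensen's inequality to the probability measure proportional to $f\otimes\tilde f$, and use Lemma~\ref{lem:log}. We obtain
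\[
 \E\log Y_{n+m+1}\ge\E\log Y_n+\E\log Y_m-C_A .
\]
So $b_n=\E\log Y_{n-1}-C_A$, $n\ge2$, is superadditive, and
\[
 \ell_A:=\lim_n\frac1n\E\log Y_n=\sup_n\frac{b_n}n .
\]
The same argument for the discrete model gives $b_n^\eps/n\le\Lambda_k^\eps$. Letting $\eps\to0$ at fixed $n$, we conclude that $\ell_A\le\Lambda^*$ for every $A$.

\emph{Upper bound.} Apply Lemma~\ref{lem:finite-rank} to the operators ${\wedge^k}G^z_{n-1,n}$ and to indicators of boxes. Let $A$ contain the finitely many boxes that it provides, and fix $\eta>0$. For infinitely many $n$,
\[
 \Prob\bigl(\log Y_n>n(\Lambda_k-\eta)\bigr)>\tfrac13,\qquad
 \Prob\bigl(\log Y_n\ge n(\Lambda_k+\eta)\bigr)<\tfrac16 .
\]
For each such $n$, the same inequalities hold for $Y_n^\eps$ when $\eps$ is small. Lemmas~\ref{lem:tail} and~\ref{lem:log} give $\E\log Y_n\ge n(\Lambda_k-C\eta)$ with an absolute constant $C$. Hence $\Lambda_k\le\ell_A$, and therefore $\Lambda_k=\ell_A=\Lambda^*$.

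\emph{Boxes.} Enlarge $A$ to contain $R$ and $R'$. Jensen's inequality, applied to the first and last time steps, gives $\E\log Y_{n+2}(R,R')\ge\E\log Y_n(A,A)-C$. Thus the nonnegative variable
\[
 \log\bigl(C\|{\wedge^k}G^z_{0,n}\|\bigr)-\log Y_n(R,R')
\]
has mean $o(n)$. The $L^1$ convergence in Kingman's theorem finishes the proof.
\end{proof}

\subsection{Complex twists}\label{subsec:complex}

\begin{lemma}\label{lem:zero-free}
For boxes $R,R'$, almost surely the entire function $\theta\mapsto Y_n(R,R')$ has no zeros in the strip $|\Im\theta|<\pi$.
\end{lemma}

\begin{proof}
Extend the sides of the boxes by $I_{i+k}=I_i+L$ and $I'_{j+k}=I'_j+L$. In the notation of Lemma~\ref{lem:zeros}, $Y_n^\eps(R,R')=\det M(z)$ with
\[
 \mathbf M=\eps^{-1}\,O\,\Phi^\eps_{0,n}\,(O')^{\mathsf T}.
\]
Here $O$ and $O'$ record the lengths of the intersections of the intervals with the cells at times $n$ and $0$. Intervals and cells are both ordered, so only the identity permutation contributes to a minor of $O$ or $O'$. These two matrices are therefore totally nonnegative.

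After the diagonal part of \eqref{eq:scaled} is removed by an integrating factor, it becomes an ordinary differential equation $\dot u_j=c_j(t)u_{j+1}$, with continuous positive coefficients that are $N$-periodic in $j$. Euler's scheme thus approximates $\Phi^\eps_{0,n}$ by finite products of periodic nonnegative bidiagonal matrices. The resulting approximations of $\mathbf M$ are banded and totally nonnegative, and their symbols converge to $M(z)$ locally uniformly.

By Lemma~\ref{lem:zeros}, each approximating determinant is either zero-free in the strip or identically zero. By Hurwitz's theorem, this alternative passes to $Y_n^\eps$, and then to $Y_n$ along an almost surely convergent subsequence. Lemma~\ref{lem:log} excludes the second possibility.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix boxes $R,R'$. By Lemma~\ref{lem:zero-free}, $\chi_n(\theta)=n^{-1}\log Y_n(R,R')$ has a holomorphic branch in the strip that is real on $\R$. By the path representation, $Y_n$ is a Laurent series in $e^\theta$ with nonnegative coefficients. Hence $\Re\chi_n(\theta)\le\chi_n(\Re\theta)$, and $\chi_n$ is convex on $\R$.

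By Proposition~\ref{prop:real}, every subsequence has a further subsequence along which, almost surely, $\chi_n\to\Lambda^*$ at all rational points. Along it, $\Re\chi_n$ is locally bounded above, so Vitali's theorem gives $\chi_n\to\Lambda^*$ throughout the strip. Therefore
\[
 \frac1n\log|Y_n(R,R')|\longrightarrow\Re\Lambda^*(\theta)\quad\text{in probability},\qquad|\Im\theta|<\pi .
\]
This implies $\Lambda_k(z)\ge\Re\Lambda^*(\theta)$. Since it holds for all boxes, Lemma~\ref{lem:finite-rank} gives the opposite inequality. Thus
\begin{equation}\label{eq:final}
 \Lambda_k(\sigma e^\theta)=\Re\Lambda^*(\theta)
\end{equation}
for $|\Im\theta|<\pi$.

It remains to treat the ray $\sigma z<0$. The functions $n^{-1}\E\log\|{\wedge^k}G^z_{0,n}\|$ are subharmonic in $z$ and decrease to $\Lambda_k$ along $n=2^l$. So $\Lambda_k$ is subharmonic, and at each point it equals the limit of its averages over small discs. The right side of \eqref{eq:final} takes equal values at $\theta=s+\ii\pi$ and $\theta=s-\ii\pi$, so it is a continuous function of $z$. Hence \eqref{eq:final} also holds for $|\Im\theta|=\pi$.

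For $|\Im\theta|\le\pi$, the numbers $\theta_1,\dots,\theta_k$ are logarithms of $z$ with $|\Im\theta_j|\le k\pi$. Every other logarithm $\zeta$ has $|\Im\zeta|\ge k\pi$. By \eqref{eq:star},
\[
 \Lambda_k(z)=\sum_{j=1}^k\lambda_j^0(z)-\frac{k^2}{2L}-\frac k{24}
\]
for all $k$ and $z$. Taking differences in $k$ and undoing the scaling proves the theorem.
\end{proof}

\section{Application: free energy and synchronization}\label{sec:application}

\begin{proof}[Proof of Corollary~\ref{cor:kardar}]
Since $D_{0,n}\ge0$, its integral lies between $Y_n(R,R)$ and $C\|{\wedge^k}G^\sigma_{0,n}\|$. Apply Proposition~\ref{prop:real} and \eqref{eq:star} with $\theta=0$, and restore $\beta$.
\end{proof}

For the second corollary we use one more known fact. The periodic kernel $G_{0,1}=G^1_{0,1}$ has a continuous positive version, and both $\sup G_{0,1}$ and $1/\inf G_{0,1}$ have finite moments \cite[Section~4]{GK2}.

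\begin{proof}[Proof of Corollary~\ref{cor:sync}]
Write $G=G_{0,n}$. By the fact above and the Borel--Cantelli lemma, the supremum and infimum of $G_{n-1,n}$ are $e^{o(n)}$ almost surely. The factorization $G=G_{n-1,n}G_{1,n-1}G_{0,1}$ then shows that $\sup G/\inf G=e^{o(n)}$. Since $L\inf G\le\|G\|\le L\sup G$, we get $G(x,y)=e^{n\lambda_1+o(n)}$ uniformly in $x,y$.

For $k=2$, the same factorization gives
\[
 c\,\|{\wedge^2}G_{0,n}\|\le\sup|D_{0,n}|\le e^{o(n)}\|{\wedge^2}G_{1,n-1}\|,
\]
so $\sup|D_{0,n}|=e^{n(\lambda_1+\lambda_2)+o(n)}$.

The ratio $Z_n(x)\tilde Z_n(x')/(Z_n(x')\tilde Z_n(x))$ is a weighted average of cross-ratios of $G$. Concentrated initial data approximate any single cross-ratio. Therefore
\[
 e^{\delta_n}-1=\sup_{x,x',y,y'}\frac{G(x,y)G(x',y')-G(x,y')G(x',y)}{G(x,y')G(x',y)}
 =e^{n(\lambda_2-\lambda_1)+o(n)} .
\]
By Theorem~\ref{thm:main}, $\lambda_1-\lambda_2=\beta^2/L+2\pi^2/L^2$.
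\end{proof}

\end{document}
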